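\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ee}{\epsilon}
\newcommand{\Na}{\nabla}
\newcommand{\pbp}{\sqrt{-1}\partial\bar\partial}
\newcommand{\uS}{\underline S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title{Bondi mass and K\"ahler non-collapsing along the Calabi flow}
\author{Claude}
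\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that along the Calabi flow on any compact K\"ahler manifold, the
volume form stays bounded in $L^p$, for some $p>1$, on every finite time
interval. Nothing is assumed about the dimension, the K\"ahler class, the
initial metric or the curvature. As a result, up to the first singular time
the potentials are uniformly H\"older continuous, the diameter is bounded, and
geodesic balls have a uniform lower volume bound. The proof rests on a higher
dimensional version of the Bondi mass. The estimates of the volume form and
the potential persist through singularities along the weak Calabi flow, and
they are uniform in time if the class contains a metric of constant scalar
curvature.
\end{abstract}

\maketitle

\section{Introduction}

The Calabi flow goes back to Calabi's 1982 paper \cite{Ca}. Its purpose is to
deform a given K\"ahler metric towards a constant scalar curvature K\"ahler
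(cscK) metric in the same class. On a compact connected K\"ahler manifold
$(M,\om)$ of complex dimension $n$, it is the equation
\begin{equation}\label{cf}
\frac{\partial\vp}{\partial t}=S(\vp)-\uS,\qquad \om_\vp=\om+\pbp\vp>0,
\end{equation}
where $S(\vp)$ is the scalar curvature of $\om_\vp$ and $\uS$ is its average.
This equation has order four and no maximum principle. For $n\ge2$ and general
initial data, the known estimates come from its gradient structure: they bound
the Calabi energy, the $K$-energy and the Mabuchi distance. In this paper we
show that an $L^p$ norm of the volume form is also under control, in every
dimension, and we deduce that the flow cannot collapse in finite time.

\subsection{K\"ahler non-collapsing}

Chen \cite{Ch3} asked which geometric conditions prevent K\"ahler forms in a
fixed class from collapsing on a Zariski open set. Li--Zheng \cite{LZ} gave one
answer and applied it to the Calabi flow. They assume that the $K$-energy is
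proper, that the Ricci curvature is bounded below, and that the Sobolev
constant and an $L^q$ norm of the scalar curvature, $q>n$, are bounded.
Chen--Cheng \cite{CC1,CC2} later proved that the flow continues as long as its
scalar curvature is bounded, and Li--Zhang--Zheng \cite{LZZ} reduced this to an
$L^q$ bound with $q>n$. Such bounds fail in general: a recent preprint
\cite{OA} constructs a Calabi flow on $\mathbb{CP}^{10}$ whose scalar curvature
blows up in finite time.

Without curvature bounds, even the $C^0$ estimate of the potential has been
open for $n\ge 2$, as far as we know. It was obtained under a uniform bound on
the Sobolev constant by Huang \cite{Hu} in the toric setting, and by
Li--Wang--Zheng \cite{LWZ} on K\"ahler surfaces. Our main theorem needs no
hypothesis.

Throughout the paper we fix an exponent
\[
1<p<1+\frac1{2n}.
\]
Let $\mu_\vp=\om_\vp^n/\int_M\om^n$ and $\mu=\mu_0$, and put
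\[
N(\vp)=1+\log\Big\|\frac{\om_\vp^n}{\om^n}\Big\|_{L^p(\mu)}\ \ge 1 .
\]

\begin{thm}\label{main}
Let $(M,\om)$ be a compact K\"ahler manifold. There is a constant
$C=C(M,\om,p)$ such that every smooth solution $\vp_t$, $0\le t<T$, of the
Calabi flow satisfies
\begin{equation}\label{mainest}
N(\vp_t)\le C\big(N(\vp_0)+t\big).
\end{equation}
\end{thm}

Thus no volume can concentrate on a set of measure zero in finite time. The
geometric consequences are collected in the next theorem.

\begin{thm}\label{noncollapse}
Let $\vp_t$, $0\le t<T$, be a smooth solution of the Calabi flow, and let
$\Lambda_t=N(\vp_0)+t$. The following hold with $C=C(M,\om,p)$.
\begin{enumerate}
\item[(a)] $\osc\vp_t\le C\Lambda_t$ and
$\diam(M,\om_{\vp_t})\le C\sqrt{\Lambda_t}$.
\item[(b)] Every geodesic ball of $\om_{\vp_t}$ of radius $r\le1$ satisfies
\[
\mu_{\vp_t}\big(B(x,r)\big)\ge\frac{r^{2n}}{C(\Lambda_t+|\log r|)^n}.
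\]
\item[(c)] For $1<q<\frac n{n-1}$ and every Lipschitz function $u$ with
$\int_Mu\,d\mu_{\vp_t}=0$,
\[
\Big(\int_M|u|^{2q}\,d\mu_{\vp_t}\Big)^{1/q}
\le C(M,\om,p,q)\,\Lambda_t\int_M|\Na u|^2_{\vp_t}\,d\mu_{\vp_t}.
\]
\item[(d)] If $T<\infty$, then as $t\to T$ the potentials converge in
$C^\alpha$, $\alpha=\alpha(n,p)>0$, to an $\om$-plurisubharmonic function whose
Monge--Amp\`ere measure has an $L^p$ density. The spaces $(M,\om_{\vp_t})$,
$t<T$, are precompact in the Gromov--Hausdorff topology.
\end{enumerate}
\end{thm}

The theorem applies in particular at the singular time of the example in
\cite{OA}. Linear growth in \eqref{mainest} is optimal. Indeed, the flow from
an extremal metric which is not cscK is a nonconstant geodesic ray, and along
it $\osc\vp_t$ grows linearly. We do not reach the endpoint $q=n/(n-1)$ in (c),
which is the Sobolev inequality assumed in \cite{LZ,LWZ}.

\subsection{The Bondi mass}

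On Riemann surfaces, Chru\'sciel \cite{Chr} proved long time existence with the
help of the Bondi mass $\int_M(\om_\vp/\om)^{3/2}\,\om$, a quantity from
general relativity. We find that it has a counterpart in dimension $n$, with
$\frac32$ replaced by $\frac{n+2}{n+1}$. On Calabi--Yau manifolds, and in the
anticanonical class of a Fano manifold, this counterpart is exactly monotone.

\begin{thm}\label{bondi}
Suppose that $\Ric(\om)=k\om+\pbp h$ for a constant $k\ge0$ and a smooth
function $h$. Let $f=\log(\om_\vp^n/\om^n)+k\vp-h$ and $0<a\le\frac1{n+1}$.
Then along the Calabi flow
\begin{align*}
\frac d{dt}\int_Me^{af}d\mu_\vp=-\frac{a(1+a)}{1-a}\int_M\Big(&(1-a)|f_{i\bar j}|^2
-a(\Delta f)^2+a|f_{ij}+af_if_j|^2\\
&+\frac{2a^2k}{1+a}|\Na f|^2\Big)e^{af}d\mu_\vp\ \le0,
\end{align*}
where derivatives and norms are those of $\om_\vp$. In particular, if $\om$ is
Ricci flat, then $\int_M(\om_\vp^n/\om^n)^{\frac{n+2}{n+1}}\,\om^n$ is
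nonincreasing.
\end{thm}

We outline the proof of Theorem \ref{main}. The time derivative of such an
integral contains a cubic term $\Ric(\Na f,\Na f)$ of unknown sign. The same
term occurs in the Bochner formula for $f$, and eliminating it between the two
identities leaves a nonnegative expression. In a general K\"ahler class we take
$f=\log(\om_\vp^n/\om^n)-\la\vp$ with $\la$ large. New terms then appear which
are quadratic in $\tr_{\om_\vp}\om$, and we absorb them by an integrated
Chern--Lu inequality. Both this choice of $f$ and a pointwise Bochner formula
with an exponential weight occur in the elliptic estimates of Chen--Cheng
\cite{CC1}.

\subsection{The weak Calabi flow}

Streets \cite{St1,St2} and Berman--Darvas--Lu \cite{BDL} continued the flow for
all time as the gradient flow of the $K$-energy in the finite energy space
$\cE^2$. This weak flow agrees with the smooth one while the latter exists.
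Potentials in $\cE^2$ may be unbounded, but our estimate shows that they do not
become so along the flow. Let $\cK_p$ be the set of continuous
$\om$-plurisubharmonic functions with zero Monge--Amp\`ere energy and with
$\om_\vp^n/\om^n\in L^p$. After adding a constant, every smooth K\"ahler
potential lies in $\cK_p$.

\begin{thm}\label{weak}
Let $\vp_t$ be the weak Calabi flow with $\vp_0\in\cK_p$. Then $\vp_t\in\cK_p$
for all $t\ge0$, and \eqref{mainest} holds. Moreover
$\osc\vp_t\le C(N(\vp_0)+t)$, and $t\mapsto\vp_t$ is continuous with values in
$C^\alpha(M)$.
\end{thm}

If the $K$-energy is proper, as in \cite{LZ}, then there is a cscK metric by
\cite{CC2}. In that case the dependence on time disappears.

\begin{thm}\label{uniform}
Suppose that $[\om]$ contains a cscK metric, and let $\vp_t$ be the weak Calabi
flow with $\vp_0\in\cK_p$. Then there is $p'>1$ such that
\[
\sup_{t\ge0}\|\om_{\vp_t}^n/\om^n\|_{L^{p'}(\mu)}<\infty ,
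\]
and $\vp_t$ converges to a cscK potential exponentially fast in $C^{\alpha'}$
for some $\alpha'>0$. At all times when $\vp_t$ is a smooth K\"ahler potential,
the estimates (a)--(c) of Theorem \ref{noncollapse} hold with $\Lambda_t$
replaced by a constant.
\end{thm}

Convergence in the weaker $d_1$ topology was proved in \cite{BDL}.

\subsection{The organization}

Section \ref{static} contains the estimates for a single metric with $L^p$
volume ratio. Section \ref{flow} is the core of the paper; there we prove
Theorems \ref{main}, \ref{noncollapse} and \ref{bondi}. Section \ref{secweak}
treats the weak flow and proves Theorem \ref{weak}. Theorem \ref{uniform} is
proved in Section \ref{seccsck}.

\section{K\"ahler metrics with $L^p$ volume ratio}\label{static}

Bounds for the diameter, the volume of balls and the Sobolev constant in terms
of the volume ratio are due to Guo--Phong--Song--Sturm \cite{GPSS1,GPSS2}; see
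also \cite{GuT,ZZ}. We need their dependence on $N(\vp)$, so we include short
proofs. As in those papers, the main tool is an auxiliary Monge--Amp\`ere
equation.

\subsection{Energy functionals}

Let $\cH$ be the space of smooth K\"ahler potentials. For a K\"ahler metric $g$
we write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$,
$|\Na u|^2=g^{i\bar j}u_iu_{\bar j}$ and $S=g^{i\bar j}R_{i\bar j}$. With
$F=F_\vp=\log(\om_\vp^n/\om^n)$ we have
\begin{equation}\label{scalar}
\Ric(\om_\vp)=\Ric(\om)-\pbp F,\qquad S(\vp)=\tr_\vp\Ric(\om)-\Delta_\vp F .
\end{equation}
The Monge--Amp\`ere energy $D$ and the functional $J_\beta$ of a closed real
$(1,1)$-form $\beta$ vanish at $0$ and have differentials
\[
dD_\vp(v)=\int_Mv\,d\mu_\vp,\qquad
d(J_\beta)_\vp(v)=\int_Mv\,(\tr_\vp\beta-\underline\beta)\,d\mu_\vp ,
\]
where $\underline\beta$ is the average of $\tr_\vp\beta$. The entropy is
$E(\vp)=\int_MF\,d\mu_\vp\ge0$. The $K$-energy is $\nu=E-J_{\Ric(\om)}$, so
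that $d\nu_\vp(v)=-\int_Mv(S-\uS)\,d\mu_\vp$. Aubin's functionals are
$I(\vp)=\int_M\vp\,(d\mu-d\mu_\vp)$ and $J(\vp)=\int_M\vp\,d\mu-D(\vp)$.

By \cite{Ti}, there is $\alpha_0\in(0,1]$ such that
\begin{equation}\label{alpha}
\int_Me^{-\alpha_0(u-\sup u)}\,d\mu\le C
\end{equation}
for all $\om$-plurisubharmonic $u$. We use the standard inequalities
\begin{equation}\label{IJ}
0\le J/n\le I-J=J_\om,\qquad I\le C(1+E).
\end{equation}
The Mabuchi distance $d$ has completion $\cE^2$, and $d(u,v)$ is comparable to
$\|u-v\|_{L^2(\mu_u)}+\|u-v\|_{L^2(\mu_v)}$ \cite{Da}. If $D(\vp)=0$, then
$\|\vp\|_\infty\le\osc\vp$ and
\begin{equation}\label{norm}
\sup\vp\le J(\vp)+C,\qquad I(\vp)+|J_\beta(\vp)|\le C_\beta\,d(0,\vp).
\end{equation}
The last bound follows from this comparison, since integration by parts gives
$|J_\beta(\vp)|\le C_\beta(I(\vp)+\|\vp\|_{L^1(\mu)})$. The Calabi flow
preserves $D$, and we always normalize $D(\vp_0)=0$.

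\subsection{Zero order estimate}

We recall Ko\l odziej's theorem \cite{Ko}. If $g\ge0$, $\int g\,d\mu=1$ and
$\int g\log^{n+1}(e+g)\,d\mu\le A$, then $\om_u^n=g\,\om^n$ has a continuous
$\om$-plurisubharmonic solution, unique up to a constant, and $\osc u\le C(A)$.
If $g\in L^q$ with $q>1$, then $u$ is H\"older continuous. The exponent depends
only on $n$ and $q$, and the H\"older seminorm is bounded in terms of
$\|g\|_{L^q}$ \cite{DDG}.

It follows that, for a suitable $\alpha=\alpha(n,p)>0$,
\begin{equation}\label{compact}
\{\vp\in\cK_p: N(\vp)\le A\}\ \text{ is compact in }C^\alpha(M)
\text{ for every }A.
\end{equation}
This set is closed because Monge--Amp\`ere measures converge weakly under
uniform convergence of potentials. Hence the topologies of $d$ and of
$C^\alpha$ agree on it. By Yau's theorem \cite{Ya} and uniqueness, every
$\vp\in\cK_p$ is a uniform limit of potentials in $\cH\cap\cK_p$ whose
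densities converge in $L^p$. Along such a sequence $N$ and $\nu$ converge.

\begin{lem}\label{C0}
For $\vp\in\cK_p$ we have $\osc\vp\le CN(\vp)$.
\end{lem}

\begin{proof}
Subtract a constant so that $\sup\vp=0$. Let $g=\om_\vp^n/\om^n$, $q=(1+p)/2$
and $U=\{\vp<-s\}$. By H\"older's inequality and \eqref{alpha},
\[
\|g1_U\|_{L^q}\le\|g\|_{L^p}\big(Ce^{-\alpha_0s}\big)^{\frac1q-\frac1p}
\le\tfrac14
\]
if $s=C_1N(\vp)$ with $C_1$ large. Choose $b\in[\frac12,1]$ so that $2g1_U+b$
has integral one, and solve $\om_v^n=(2g1_U+b)\,\om^n$ with $\sup v=0$. Then
$v\ge-C$. The open set $W=\{\vp<v-s\}$ lies in $U$, so the comparison principle
gives $\mu_v(W)\le\mu_\vp(W)\le\frac12\mu_v(W)$. Since $\mu_v\ge\mu/2$, the set
$W$ is empty. Hence $\vp\ge-s-C$.
\end{proof}

\subsection{Eigenvalue and volume estimates}

Fix $\vp\in\cH$, write $N=N(\vp)$, and set
\[
\Phi(v)=v^{1/n}\big(N+2n+\log(1/v)\big),\qquad 0<v\le1 .
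\]
Since $d\log\Phi/d\log v\ge\frac1{2n}$, we have
$\Phi(\theta v)\le\theta^{1/2n}\Phi(v)$ for $0<\theta\le1$.

\begin{lem}\label{FK}
Let $U$ be open with $0<v=\mu_\vp(U)\le\frac34$. Every Lipschitz function $u$
vanishing outside $U$ satisfies
\[
\int_Mu^2\,d\mu_\vp\le C\,\Phi(v)\int_M|\Na u|_\vp^2\,d\mu_\vp .
\]
\end{lem}

\begin{proof}
We may assume that $u$ has compact support in $U$. Choose a smooth function
$\eta$ with $0<\eta\le2/v$, $\int\eta\,d\mu_\vp=1$, and $\eta\ge7/(8v)$ on the
support of $u$. Solve $\om_\psi^n=\eta\,\om_\vp^n$. By Lemma \ref{C0},
\[
\osc(\vp-\psi)\le\ell:=C\big(N+\log(1/v)\big).
\]
Add a constant to $\psi$ so that $h=\vp-\psi$ takes values in $[\ell,2\ell]$.
On the support of $u$, the arithmetic--geometric mean inequality gives
\[
-\Delta_\vp h=\tr_\vp\om_\psi-n\ge n(\eta^{1/n}-1)\ge c\,v^{-1/n}.
\]
The lemma now follows from the inequality
$\int u^2(-\Delta_\vp h)h^{-1}d\mu_\vp\le\int|\Na u|_\vp^2\,d\mu_\vp$, which is
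an integration by parts.
\end{proof}

\begin{prop}\label{geometry}
The estimates (a)--(c) of Theorem \ref{noncollapse} hold for every $\vp\in\cH$,
with $\Lambda_t$ replaced by $N(\vp)$.
\end{prop}

\begin{proof}
The oscillation is bounded by Lemma \ref{C0}. For the rest we use the usual
arguments from a Faber--Krahn inequality (cf.\ \cite{Car}).

Let $v(r)=\mu_\vp(B(x,r))$ and $Q(r)=\Phi(v(r))/r^2$, and suppose that
$v(r)\le\frac34$. Lemma \ref{FK}, applied to
$(\frac34r-\operatorname{dist}(x,\cdot))_+$, gives
$v(r/2)\le C_1Q(r)v(r)$. If $C_1Q(r)\le4^{-2n}$, then
$v(r/2)\le4^{-2n}v(r)$ and so $Q(r/2)\le Q(r)$. By induction
$v(2^{-j}r)\le4^{-2nj}$ for all $j$, which is impossible for a smooth metric in
real dimension $2n$. Therefore
\[
v(r)>\tfrac34\qquad\text{or}\qquad\Phi(v(r))\ge c\,r^2 .
\]
Since $\Phi\le N+2n$, every ball of radius $C\sqrt N$ has measure greater than
$\frac34$. Any two such balls meet, which bounds the diameter. If $r\le1$ and
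the second alternative holds, then $c\,r^2\le v(r)^{1/2n}(N+2n)$. Hence
$\log(1/v(r))\le C(N+|\log r|)$, and substituting this in $\Phi$ gives (b).

For (c), let $\beta=1-1/q<1/n$, so that $\Phi(v)\le C_qNv^\beta$. By
subtracting a median and taking positive and negative parts, it is enough to
bound $\|u\|_{L^{2q}}$ when $u\ge0$ and $\mu_\vp(u>0)\le\frac12$. For
$j\in\mathbb Z$ put $v_j=\mu_\vp(u>2^j)$ and $u_j=\min\{(u-2^j)_+,2^j\}$. Lemma
\ref{FK} gives
\[
4^jv_{j+1}\le C_qNv_j^\beta\int_M|\Na u_j|^2d\mu_\vp .
\]
Multiply by $4^{j(q-1)}$ and sum over $j$. For $X=\sum4^{jq}v_j$ we get
$X\le C_qNX^\beta\int|\Na u|^2d\mu_\vp$. Since $X$ is comparable to
$\int u^{2q}d\mu_\vp$, this proves (c).
\end{proof}

\section{Estimates along the Calabi flow}\label{flow}

\subsection{An integral identity}

In this subsection $g$ is the metric of $\om_\vp$ for some $\vp\in\cH$, $f$ is
any smooth real function, and $0<a<1$. We compute in unitary frames of $g$ and
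write $\Ric=\Ric(\om_\vp)$. Set
\[
w=e^{af},\quad H=\pbp f,\quad L=\Delta f,\quad P=|\Na f|^2,\quad
Y_{ij}=f_{ij}+af_if_j,
\]
and
\[
\av{u}=\int_Mu\,w\,d\mu_\vp .
\]
For real $(1,1)$-forms let $\beta\cdot\beta'=\beta_{i\bar j}\beta'_{j\bar i}$
and $\beta[f]=\beta_{i\bar j}f_{\bar i}f_j$. We have $\Delta w=aw(L+aP)$, and
so
\begin{equation}\label{id0}
\av{L}=-a\av{P}.
\end{equation}
If $\beta$ is closed, then $\Na_{\bar j}\tr\beta=\Na_{\bar i}\beta_{i\bar j}$.
Integrating by parts twice gives
\begin{equation}\label{id1}
\int_M\tr\beta\;\Delta w\,d\mu_\vp=\int_M\beta_{i\bar j}w_{j\bar i}\,d\mu_\vp
=a\av{\beta\cdot H+a\beta[f]}.
\end{equation}

\begin{lem}\label{identity}
Let $\rho=\Ric+H$ and $\Theta=-a^{-1}\int_MS\,\Delta w\,d\mu_\vp$. Then
\begin{equation}\label{key}
(1-a)\,\Theta=\av{-(1-a)\Ric\cdot H-aL^2+a|Y|^2+a^2\rho[f]}.
\end{equation}
\end{lem}

\begin{proof}
Taking $\beta=\Ric$ in \eqref{id1}, we get
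\begin{equation}\label{id2}
\Theta=-\av{\Ric\cdot H+a\Ric[f]}.
\end{equation}
Next, $wY_{ij}=\Na_j(wf_i)$. The Ricci identity gives
$\Na_jf_{\bar i\bar j}=L_{\bar i}+R_{j\bar i}f_{\bar j}$. Hence
\begin{align*}
\av{|Y|^2}&=-\av{f_i\,\Na_j(f_{\bar i\bar j}+af_{\bar i}f_{\bar j})}\\
&=-\av{f_iL_{\bar i}+\Ric[f]+aH[f]+aLP}.
\end{align*}
One more integration by parts shows that $-\av{f_iL_{\bar i}}=\av{L^2+aLP}$.
Thus the terms $LP$ cancel. Substituting $H=\rho-\Ric$, we obtain
\begin{equation}\label{id3}
(1-a)\av{\Ric[f]}=\av{L^2-|Y|^2-a\rho[f]}.
\end{equation}
Eliminating $\av{\Ric[f]}$ between \eqref{id2} and \eqref{id3} proves
\eqref{key}.
\end{proof}

\subsection{Proof of Theorem \ref{bondi}}

\begin{proof}[Proof of Theorem \ref{bondi}]
For this $f$ we have $\rho=k\om_\vp$. Therefore $S-\uS=-L$,
$\Ric\cdot H=kL-|H|^2$ and $\rho[f]=kP$. By \eqref{id0} and \eqref{key},
\[
(1-a)\Theta=\av{(1-a)|H|^2-aL^2+a|Y|^2+akP}.
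\]
Along the flow, $\partial_tf=\Delta S+k(S-\uS)$ and
$\partial_t\,d\mu_\vp=\Delta S\,d\mu_\vp$. Hence
\[
\frac d{dt}\int_Mw\,d\mu_\vp=\av{(1+a)\Delta S-akL}
=-a(1+a)\Theta+a^2k\av{P}.
\]
These two identities give the stated formula. Since $L^2\le n|H|^2$, its
integrand is nonnegative when $(n+1)a\le1$.
\end{proof}

\subsection{General K\"ahler classes}

We first prove an integrated form of the Chern--Lu inequality. It bounds from
below the term that will replace $\rho[f]$ in \eqref{key}.

\begin{lem}\label{chernlu}
Let $\chi$ be a K\"ahler form with bisectional curvature at most $\kappa$,
where $\kappa\ge0$, and let $\sigma=\tr_\vp\chi$. Then
\[
a^2\av{\chi[f]}\ge\av{\Ric\cdot\chi+4a\sigma L-a\chi\cdot H-\kappa\sigma^2}.
\]
\end{lem}

\begin{proof}
The Chern--Lu inequality \cite{Lu} states that
\begin{equation}\label{CL}
\Delta\sigma\ge\frac{|\Na\sigma|^2}\sigma+\Ric\cdot\chi-\kappa\sigma^2 .
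\end{equation}
Integrating by parts once or twice, we have
\[
\av{\Delta\sigma}=-a\av{\re(\sigma_if_{\bar i})}=a\av{\sigma L+a\sigma P}.
\]
Expanding $\av{\sigma^{-1}|\Na\sigma+2a\sigma\Na f|^2}\ge0$ therefore gives
\[
\av{\sigma^{-1}|\Na\sigma|^2}\ge4\av{\Delta\sigma}-4a^2\av{\sigma P}
=4a\av{\sigma L}.
\]
On the other hand, $\av{\Delta\sigma}=a\av{\chi\cdot H+a\chi[f]}$ by
\eqref{id1}. Inserting both facts in the integral of \eqref{CL} against
$w\,d\mu_\vp$ proves the lemma.
\end{proof}

From now on
\[
a=p-1\in\Big(0,\frac1{2n}\Big),\qquad\chi=\la\om+\Ric(\om).
\]
As $\la\to\infty$, the form $\chi/\la$ converges smoothly to $\om$, so the
curvature of $\chi$ is $O(1/\la)$. We fix $\la\ge1$ so large that $\chi$ is
K\"ahler and has bisectional curvature at most $a/2$. We take
\[
f=F_\vp-\la\vp,\qquad
\cB(\vp)=\int_Me^{af}\,d\mu_\vp=\int_Me^{pF_\vp-a\la\vp}\,d\mu ,
\]
and call $\cB$ the Bondi mass. Its differential is
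\begin{equation}\label{dB}
d\cB_\vp(v)=\int_Mv\,(p\,\Delta w-a\la w)\,d\mu_\vp .
\end{equation}

\begin{prop}\label{massineq}
There are constants $c,C>0$, depending only on $(M,\om)$ and $p$, such that for
every $\vp\in\cH$,
\[
d\cB_\vp\big(S(\vp)-\uS\big)\le C\,\cB(\vp)
-c\int_M\big(|\Ric(\om_\vp)|_\vp^2+(\tr_\vp\chi)^2\big)e^{af}\,d\mu_\vp .
\]
\end{prop}

\begin{proof}
By \eqref{scalar} we have $\rho=\chi-\la\om_\vp$. Equivalently,
\begin{equation}\label{HL}
H=\chi-\Ric-\la\om_\vp,\qquad L=\sigma-S-n\la .
\end{equation}
By \eqref{id0}, $a^2\av{\rho[f]}=a^2\av{\chi[f]}+a\la\av{L}$. We drop $|Y|^2$
in \eqref{key} and apply Lemma \ref{chernlu} with $\kappa=a/2$. This gives
\begin{align*}
(1-a)\Theta\ge\big\langle&-(1-a)\Ric\cdot H-aL^2+\Ric\cdot\chi\\
&+4a\sigma L-a\chi\cdot H-\tfrac a2\sigma^2+a\la L\big\rangle .
\end{align*}
Now substitute \eqref{HL}. The terms which contain $\la$ explicitly are bounded
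by $C(1+|\Ric|+\sigma)$. The remaining terms add up to $Q-\frac a2\sigma^2$,
where
\begin{align*}
Q&=-(1-a)\Ric\cdot(\chi-\Ric)-a(\sigma-S)^2+\Ric\cdot\chi\\
&\qquad+4a\sigma(\sigma-S)-a\chi\cdot(\chi-\Ric)\\
&=(1-a)|\Ric|^2-aS^2-2a\Ric\cdot(\sigma\om_\vp-\chi)+a(3\sigma^2-|\chi|^2).
\end{align*}
Since $\chi>0$, we have $|\chi|^2\le\sigma^2$ and
\[
|\sigma\om_\vp-\chi|^2=(n-2)\sigma^2+|\chi|^2\le(n-1)\sigma^2 .
\]
Hence $2\Ric\cdot(\sigma\om_\vp-\chi)\le(n-1)|\Ric|^2+\sigma^2$. Together with
$S^2\le n|\Ric|^2$, this yields
\[
Q\ge(1-2na)|\Ric|^2+a\sigma^2 .
\]
We have shown that
\[
(1-a)\Theta\ge\av{(1-2na)|\Ric|^2+\tfrac a2\sigma^2-C(1+|\Ric|+\sigma)},
\]
and here $1-2na>0$. Finally, \eqref{dB} gives
\[
d\cB_\vp(S-\uS)=-ap\,\Theta-a\la\av{S-\uS}.
\]
Young's inequality absorbs the terms linear in $|\Ric|$ and $\sigma$. Since
$\av{1}=\cB(\vp)$, the proposition follows.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{noncollapse}}

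The next lemma compares the Bondi mass with the $L^p$ norm of the volume ratio.

\begin{lem}\label{compare}
For $\vp\in\cK_p$ we have $C^{-1}N(\vp)\le1+\log\cB(\vp)\le CN(\vp)$.
\end{lem}

\begin{proof}
The upper bound follows from Lemma \ref{C0}, because
$\|\vp\|_\infty\le\osc\vp$. Since $D(\vp)=0$, we have
$-\int\vp\,d\mu_\vp=I-J$. So Jensen's inequality and \eqref{IJ} give
\[
\log\cB\ge aE+a\la(I-J)\ge\frac{a\la}n\,J\ge0 .
\]
By \eqref{norm} we conclude that
\[
\log\int_Me^{pF}d\mu\le\log\cB+a\la\sup\vp\le(n+1)\log\cB+C .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{massineq}, $\frac d{dt}\log\cB(\vp_t)\le C$. Integrate in
time, and apply Lemma \ref{compare} at the times $0$ and $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noncollapse}]
Parts (a)--(c) follow from Theorem \ref{main} and Proposition \ref{geometry}.
Suppose that $T<\infty$. The Calabi energy is nonincreasing, so
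$t\mapsto\vp_t$ is Lipschitz for the distance $d$. By Theorem \ref{main} this
curve stays in a set of the form \eqref{compact}. Hence it converges in
$C^\alpha$ to an element of $\cK_p$. By (b), the number of disjoint balls of
any given radius is bounded uniformly in $t$. Together with (a), this is
Gromov's criterion for precompactness.
\end{proof}

\section{The weak Calabi flow}\label{secweak}

We recall the construction in \cite{St1,BDL}. The $K$-energy extends to a
convex lower semicontinuous function on the complete CAT(0) space $\cE^2$.
Every point of $\cE^2$ is a limit of points of $\cH$ along which $\nu$
converges. For $\tau>0$ and $\psi\in\cE^2$, the function
$\nu+d(\psi,\cdot)^2/(2\tau)$ has a unique minimizer $R_\tau\psi$. The weak
flow is
\begin{equation}\label{mayer}
\vp_t=\lim_{m\to\infty}(R_{t/m})^m\vp_0 .
\end{equation}
It is continuous in $t$. Both $R_\tau$ and $\vp_0\mapsto\vp_t$ are
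$1$-Lipschitz.

We will apply Proposition \ref{massineq} to each step in \eqref{mayer}, in the
spirit of the flow interchange method of \cite{MMS}. For this we need the
convexity of $\cB$ along geodesics and the regularity of $R_\tau\psi$. The
latter comes from the estimates of Chen--Cheng. Hisamoto \cite{Hi} has recently
used the same kind of estimates for an $\ee$-geodesic version of this step.

Let $\cP=\{u\in C^2(M):\om_u>0\}$, with the $C^2$ topology, and let
\[
\cW=\cP\cap\bigcap_{q<\infty}W^{4,q}(M).
\]
Both sides of the inequality in Proposition \ref{massineq} are continuous in
the $W^{4,q}$ topology for $q>2n$. So that inequality holds on $\cW$.

\subsection{Convexity of the Bondi mass}

For $\psi,u\in\cP$, let $\gamma_s$, $0\le s\le1$, be the weak geodesic from
$\psi$ to $u$. It is the largest subgeodesic lying below these boundary values,
and it is convex in $s$. Its final velocity is
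\[
\xi(\psi,u)=\lim_{s\to1}\frac{u-\gamma_s}{1-s}.
\]
If $\psi,u\in\cH$, then by \cite{Ch1} the geodesic is the $C^1$ limit of smooth
$\ee$-geodesics with the same endpoints. These solve
\begin{equation}\label{epsgeo}
c:=\ddot\gamma-|\Na\dot\gamma|_\gamma^2=\ee\,e^{-F_\gamma},
\end{equation}
and $|\gamma|$ and $\ddot\gamma$ are bounded independently of $\ee$.

\begin{lem}\label{velocity}
The map $\xi:\cP\times\cP\to C^0(M)$ is continuous, and
\begin{equation}\label{xibound}
u-\psi\le\xi(\psi,u)\le\sup(u-\psi).
\end{equation}
For $\phi,\psi,u\in\cP$ we have
\begin{gather}
\int_M\xi(\psi,u)\,d\mu_u=D(u)-D(\psi),\qquad
\|\xi(\psi,u)\|_{L^2(\mu_u)}=d(\psi,u),\label{xiint}\\
\|\xi(\psi,u)-\xi(\phi,u)\|_{L^2(\mu_u)}\le d(\psi,\phi).\label{xinpc}
\end{gather}
\end{lem}

\begin{proof}
The lower bound in \eqref{xibound} is convexity in $s$. The upper bound follows
by comparison with the subgeodesic $u-(1-s)\sup(u-\psi)$.

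Let $(\psi,u)$ and $(\psi',u')$ lie near a fixed pair, with
$\|u-u'\|_{C^2}\le\delta^2$ and $\|\psi-\psi'\|_{C^0}\le\delta$. For small
$\delta$, the function $v=u+(u'-u)/\delta$ lies in $\cP$. Then
\[
(1-\delta)\gamma_s+\delta v-C\delta(1-s)
\]
is a subgeodesic which equals $u'$ at $s=1$ and is at most $\psi'$ at $s=0$.
Hence $\xi(\psi',u')\le(1-\delta)\xi(\psi,u)+C\delta$. Exchanging the two pairs
gives $\|\xi(\psi',u')-\xi(\psi,u)\|_\infty\le C\delta$. Since $\xi(\psi,u)$ is
a continuous function for smooth endpoints, this proves the first assertion.

It now suffices to prove \eqref{xiint} and \eqref{xinpc} for smooth potentials.
In that case \eqref{xiint} follows from \cite{Ch1}. For \eqref{xinpc}, take a
smooth path $\phi_r$ from $\phi$ to $\psi$, and join each $\phi_r$ to $u$ by an
$\ee$-geodesic. The norm $\|\partial_r\gamma\|_{L^2(\mu_\gamma)}$ is a convex
function of $s$ by \cite{CaCh}, and it vanishes at $s=1$. Therefore
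\[
\|\partial_r\dot\gamma|_{s=1}\|_{L^2(\mu_u)}
\le\|\partial_r\phi_r\|_{L^2(\mu_{\phi_r})}.
\]
Integrate in $r$, let $\ee\to0$, and take the infimum over paths.
\end{proof}

\begin{lem}\label{convex}
Let $G$ be one of $\nu$, $J_\chi$ and $\cB$. For $\psi\in\cP$ and $u\in\cW$,
\[
G(u)\le G(\psi)+dG_u\big(\xi(\psi,u)\big).
\]
\end{lem}

\begin{proof}
By Lemma \ref{velocity} we may assume that $\psi,u\in\cH$. The cases of $\nu$
and $J_\chi$ are then known; see \cite{BB} and \cite{Ch2}. For $\cB$, we
compute along an $\ee$-geodesic.

Write $s=\zeta+\bar\zeta$, and let $\Omega=\om+\pbp\gamma$ on the product of
$M$ with a strip. The vector field
$Z=\partial_\zeta-g_\gamma^{j\bar k}\dot\gamma_{\bar k}\partial_j$ is
$\Omega$-orthogonal to $M$, and $\Omega_{Z\bar Z}=c$. For a function $v$, let
$v_{Z\bar Z}$ be its complex Hessian in the direction $Z$. Since $\Omega$ is
closed, integration of $\pbp w\wedge\Omega^n$ over $M$ gives
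\[
\frac{d^2}{ds^2}\cB(\gamma_s)=\int_M(w_{Z\bar Z}+c\,\Delta w)\,d\mu_\gamma .
\]
By the Bochner formula for $|\Na\dot\gamma|^2$ (cf.\ \cite{Sc}),
\begin{align*}
(\log\det g_\gamma)_{Z\bar Z}
&=\Delta\ddot\gamma-|\dot\gamma_{i\bar j}|^2
-2\re\big((\Delta\dot\gamma)_{\bar k}\dot\gamma_k\big)-\Ric[\dot\gamma]\\
&=\Delta c+|\dot\gamma_{ij}|^2 .
\end{align*}
We also have $\pbp f=\pbp\log\det g_\gamma+\chi-\la\Omega$, with $\chi\ge0$.
Hence $w_{Z\bar Z}\ge aw\,f_{Z\bar Z}\ge aw(\Delta c-\la c)$, and so
\[
\frac{d^2}{ds^2}\cB(\gamma_s)\ge\int_Mc\,(p\,\Delta w-a\la w)\,d\mu_\gamma .
\]
By \eqref{epsgeo}, $\Na c=-c\,\Na(f+\la\gamma)$. Thus
\begin{align*}
\int_Mc\,\Delta w\,d\mu_\gamma
&=a\int_Mcw\big(|\Na f|^2+\la\re(\gamma_if_{\bar i})\big)d\mu_\gamma\\
&\ge-\frac{a\la^2}4\int_Mcw\,|\Na\gamma|^2d\mu_\gamma .
\end{align*}
Since $0<c\le\ddot\gamma\le C$, we have
$cw=\ee^ac^{1-a}e^{-a\la\gamma}\le C\ee^a$. Since $\Delta\gamma\le n$, we have
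$\int|\Na\gamma|^2d\mu_\gamma\le n\osc\gamma$. It follows that
$\frac{d^2}{ds^2}\cB(\gamma_s)\ge-C\ee^a$. Apply Taylor's formula at $s=1$ and
let $\ee\to0$.
\end{proof}

\subsection{A compactness lemma}

For $s\in[0,1]$ put $\eta_s=s\Ric(\om)-(1-s)\la\om$. The next lemma is
essentially due to Chen--Cheng.

\begin{lem}\label{CC}
Let $u\in\cW$ satisfy $D(u)=0$, $E(u)\le A$ and
\[
\Delta_uF_u=h+\tr_u\eta_s
\]
for some $s\in[0,1]$ and some continuous function $h$.
\begin{enumerate}
\item[(a)] If $h\ge-A$, then $\osc u\le C(A)$.
\item[(b)] If $|h|\le A$, then
$\|u\|_{W^{4,q}}+\|F_u\|_{W^{2,q}}\le C(A,q)$ for all $q<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We first reduce to smooth $u$. Using a partition of unity $\theta_j$ in
coordinate charts and a mollifier $\varrho_\delta$, let
$u_\delta=\sum(\theta_ju)*\varrho_\delta$. Then $u_\delta\to u$ in $C^3$. We
can write $h$ as $\mathcal A_uu$ plus terms which depend continuously on
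$u\in C^3$. Here $\mathcal A_u$ is a fourth order operator whose coefficients
are smooth functions of $x$ and $\partial^2u$. In particular
$\mathcal A_u(\theta_ju)$ is continuous. The coefficients of
$\mathcal A_{u_\delta}$ at $x$ and those of $\mathcal A_u$ at $y$ differ by
$O(\delta)$ when $|x-y|\le\delta$. So for $q>2n$, H\"older's inequality gives
\[
\mathcal A_{u_\delta}\big((\theta_ju)*\varrho_\delta\big)
=\big(\mathcal A_u(\theta_ju)\big)*\varrho_\delta+O(\delta^{1-2n/q}).
\]
Thus the functions $h$ belonging to $u_\delta$ converge uniformly, and it
suffices to treat $u\in\cH$. In that case (b) is the main estimate of
\cite{CC1}; see also \cite{CC2}.

For (a) we adapt the $C^0$ estimate of \cite{CC1}. Normalize $\sup u=0$, and
enlarge $A$ so that $\eta_s\ge-A\om$. Write $F=F_u$. Let
$b=\int\sqrt{1+F^2}\,d\mu_u\le A+C$, and solve
\[
\om_v^n=b^{-1}\sqrt{1+F^2}\,\om_u^n,\qquad\sup v=0 .
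\]
Put $\ee=\alpha_0/3$, $\delta=\alpha_0/(A+1)$ and $G=F-(A+1)u+\ee v$. Then
\[
\Delta_uG\ge\ee\tr_u\om_v-C\ge\ee n(|F|/b)^{1/n}-C .
\]
So $\Delta_uG\ge-C$ everywhere, and $\Delta_uG\ge1$ where $|F|\ge C_1$, for a
suitable $C_1=C_1(A)$. Since $\int e^{\delta G}\Delta_uG\,d\mu_u\le0$, we get
\[
\int_Me^{\delta G}d\mu_u\le C\int_{\{|F|\le C_1\}}e^{\delta G}d\mu_u
\le C\int_Me^{-\alpha_0u}d\mu\le C .
\]
As $u\le0$, this bounds $\int e^{(1+\delta)F+\delta\ee v}d\mu$. Also
$\int e^{-(2+\delta)\ee v}d\mu\le C$ by \eqref{alpha}. H\"older's inequality
now bounds $\int e^{(1+\delta/2)F}d\mu$, and Ko\l odziej's theorem gives (a).
\end{proof}

\subsection{Regularity of one step}

\begin{prop}\label{step}
Let $\psi\in\cP$ with $D(\psi)=0$, and let $\tau>0$. Then $u=R_\tau\psi$
belongs to $\cW$, satisfies $D(u)=0$, and solves
\begin{equation}\label{EL}
S(u)-\uS=\xi(\psi,u)/\tau .
\end{equation}
\end{prop}

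\begin{proof}
We solve \eqref{EL} by the Leray--Schauder theorem, and then show that the
solution is the minimizer.

\emph{Step 1. The map.} Let $X$ be the Banach space of $C^1$ functions with
$\mu$-mean zero. For $G\in X$, let $u$ be the potential with $D(u)=0$ for which
$F_u-G$ is constant. By Chen--He \cite{CH}, it exists and lies in $W^{3,q}$ for
every $q>2n$, with norm bounded in terms of $\|G\|_{C^1}$. Hence $G\mapsto u$
is continuous, and it maps bounded sets into compact subsets of $\cP$. For
$\theta\in[0,2]$, define $\Psi(G,\theta)=G'\in X$ by
\[
\Delta_uG'=
\begin{cases}
\theta\la(n-\tr_u\om),&\theta\in[0,1],\\
\tr_u\eta_s+(1-s)n\la-s\uS-s\,\xi(\psi,u)/\tau,&\theta=1+s\in[1,2].
\end{cases}
\]
By Lemma \ref{velocity}, the right side has $\mu_u$-mean zero and depends
continuously on $(u,\theta)$ in $C^0$. By the linear $W^{2,q}$ estimates,
$\Psi$ is continuous and compact, and $\Psi(\cdot,0)=0$. At a fixed point we
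have $F_u\in W^{2,q}$ for all $q$. Differentiating the Monge--Amp\`ere equation
then shows that $u\in\cW$.

\emph{Step 2. The fixed points are bounded.} If $\theta\le1$, then
$F_u-\theta\la u$ is constant, and the maximum principle gives $G=0$.

Let $\theta=1+s$, and write $\xi=\xi(\psi,u)$. The functional
\[
\nu_s=\nu+(1-s)J_\chi=E-sJ_{\Ric(\om)}+(1-s)\la J_\om
\]
satisfies $d(\nu_s)_u(v)=-\frac s\tau\int v\,\xi\,d\mu_u$. By Lemma
\ref{convex} and \eqref{xiint},
\[
\nu_s(u)+\frac s\tau\,d(\psi,u)^2\le\nu_s(\psi)\le C .
\]
In this step constants may depend on $\psi$ and $\tau$, but not on $s$. By
\eqref{IJ} and \eqref{norm},
\[
E(u)\le C+s\big(C+Cd(\psi,u)-d(\psi,u)^2/\tau\big)\le C ,
\]
and therefore $\sup u\le C$. Then $\xi\le C$ by \eqref{xibound}, so Lemma
\ref{CC}(a) bounds $\osc u$. This gives $\xi\ge-C$, again by \eqref{xibound}.
Now Lemma \ref{CC}(b) bounds $G$ in $C^1$.

By \cite[Theorem 11.6]{GT}, there is a fixed point for $\theta=2$. In view of
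\eqref{scalar}, the corresponding potential $u$ solves \eqref{EL}.

\emph{Step 3. The solution is the minimizer.} Let $\phi\in\cH$. By Lemma
\ref{convex}, \eqref{EL}, \eqref{xiint} and \eqref{xinpc},
\begin{align*}
\nu(\phi)-\nu(u)&\ge\frac1\tau\int_M\xi(\psi,u)\,\xi(\phi,u)\,d\mu_u\\
&\ge\frac1{2\tau}\big(d(\psi,u)^2+d(\phi,u)^2-d(\psi,\phi)^2\big).
\end{align*}
By approximation, this inequality between the outer terms holds for all
$\phi\in\cE^2$. Hence $u=R_\tau\psi$.
\end{proof}

\subsection{Proof of Theorem \ref{weak}}

\begin{proof}[Proof of Theorem \ref{weak}]
Let $\psi\in\cP$ with $D(\psi)=0$, and let $u=R_\tau\psi$. Lemma \ref{convex}
and Propositions \ref{step} and \ref{massineq} give
\[
\cB(u)\le\cB(\psi)+\tau\,d\cB_u\big(S(u)-\uS\big)\le\cB(\psi)+C\tau\,\cB(u).
\]
Since $u\in\cP$ and $D(u)=0$, we can iterate. For smooth $\vp_0$ and large $m$,
\[
\cB\big((R_{t/m})^m\vp_0\big)\le(1-Ct/m)^{-m}\,\cB(\vp_0).
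\]
By Lemma \ref{compare}, these potentials satisfy $N\le C(N(\vp_0)+t)$. By
\eqref{compact}, their limit $\vp_t$ lies in $\cK_p$ and satisfies the same
bound.

A general $\vp_0\in\cK_p$ is a uniform limit of smooth potentials along which
$N$ converges. The flow is $1$-Lipschitz in the initial data, so
\eqref{compact} gives the same conclusion for it. The bound on the oscillation
follows from Lemma \ref{C0}, and continuity in $C^\alpha$ follows from
\eqref{compact}.
\end{proof}

\section{K\"ahler classes with cscK metrics}\label{seccsck}

In this section the set $\cM$ of cscK potentials with $D=0$ is nonempty, and
$\vp_t$ is the weak flow from a fixed $\vp_0\in\cK_p$. Constants may depend on
$\vp_0$. The points of $\cM$ minimize $\nu$ by Lemma \ref{convex}. Let
$|\partial\nu|$ be the metric slope of $\nu$, and let
$\delta(t)=d(\vp_t,\cM)$.

We use some standard properties of gradient flows of convex functions; see
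\cite[Theorems 3.1.6 and 4.3.2]{AGS} and \cite[Chapter 5]{Ba}. Neither the flow
nor $R_\tau$ increases $\nu$ or the distance to a point of $\cM$. Moreover, for
$s>0$,
\begin{equation}\label{slope}
\begin{gathered}
d(\psi,R_\tau\psi)\le\tau|\partial\nu|(\psi),\qquad
|\partial\nu|(\vp_{t+s})\le\frac{\delta(t)}s,\\
\nu(\vp_{t+s})-\inf\nu\le\frac{\delta(t)^2}{2s}.
\end{gathered}
\end{equation}

\subsection{The distance to the cscK metrics}

\begin{lem}\label{error}
Let $u\in\cW$ have continuous scalar curvature, and suppose that $D(u)=0$,
$E(u)\le A$ and $|S(u)|\le A$. Then
\[
d(u,\cM)\le C(A)\,\|S(u)-\uS\|_{L^2(\mu_u)} .
\]
\end{lem}

\begin{proof}
Suppose that $d(u_j,\cM)>j\,\|S(u_j)-\uS\|_{L^2(\mu_{u_j})}$ for a sequence of
such potentials. By Lemma \ref{CC}(b) with $s=1$, a subsequence converges in
$C^3$, and weakly in $W^{4,q}$, to some $m\in\cW$. The distances $d(u_j,\cM)$
are bounded, so $S(m)=\uS$. By elliptic regularity, $m\in\cM$.

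The linearization of $S$ at $m$ is $-\mathcal L$, where $\mathcal L$ is the
Lichnerowicz operator of $\om_m$. Let $\mathfrak k$ be the space of real
functions in its kernel with $\mu_m$-mean zero. Their gradients are real
holomorphic vector fields. Pulling back $\om_m$ by the flows of these fields
gives a smooth map $\mathfrak k\to\cM$ which sends $0$ to $m$ and whose
differential there is the inclusion. By the implicit function theorem, there
are $m_j\in\cM$ converging smoothly to $m$ such that $v_j=u_j-m_j$ is
orthogonal to $\mathfrak k$ in $L^2(\mu_m)$.

Since $D(u_j)=D(m_j)$, we have $\int v_j\,d\mu_m=o(\|v_j\|_{L^2})$. The
operator $S$ is linear in the fourth derivatives of the potential, and
$u_j\to m$ in $C^3$. Therefore
\[
S(u_j)-\uS=S(u_j)-S(m_j)=-\mathcal Lv_j+o(\|v_j\|_{W^{4,2}})
\quad\text{in }L^2 .
\]
The elliptic estimate for $\mathcal L$ now gives
\[
d(u_j,m_j)\le C\|v_j\|_{W^{4,2}}\le C\|S(u_j)-\uS\|_{L^2},
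\]
which is a contradiction.
\end{proof}

\begin{lem}\label{error2}
If $\tau\ge1$ and $\osc\vp_t\le A\tau$, then
$\delta(t)\le\big(\tau+C(A)\big)|\partial\nu|(\vp_t)$.
\end{lem}

\begin{proof}
Let $\psi\in\cH\cap\cK_p$ approximate $\vp_t$ uniformly and in $K$-energy, and
let $u=R_\tau\psi$. The quantities $\nu$ and $d(0,\cdot)$ are bounded above at
$\psi$ and at $u$, independently of $t$ and $\tau$. By \eqref{norm}, so are
$E(u)$, $\sup u$ and $\sup\psi$.

By \eqref{xibound}, $\xi(\psi,u)\le C+A\tau$. Hence $S(u)\le C(A)$ by
\eqref{EL}, and Lemma \ref{CC}(a) gives $\osc u\le C(A)$. Then
$\xi(\psi,u)\ge u-\psi\ge-C(A)$, so $|S(u)|\le C(A)$. Lemma \ref{error} and
\eqref{xiint} give $d(u,\cM)\le C(A)\,d(\psi,u)/\tau$. Thus
\[
d(\psi,\cM)\le\big(1+C(A)/\tau\big)\,d(\psi,R_\tau\psi).
\]
Let $\psi\to\vp_t$ and use the first inequality in \eqref{slope}.
\end{proof}

\subsection{Proof of Theorem \ref{uniform}}

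\begin{proof}[Proof of Theorem \ref{uniform}]
\emph{Step 1. Decay faster than any power.} By Theorem \ref{weak},
$\osc\vp_{2t}\le Ct$ for $t\ge1$. Given $\ee>0$, apply Lemma \ref{error2} at
time $2t$ with $\tau=\ee t$. By \eqref{slope}, for large $t$ we get
\[
\delta(2t)\le\big(\ee t+C(\ee)\big)\frac{\delta(t)}t\le2\ee\,\delta(t).
\]
Since $\delta$ is nonincreasing, $\delta(t)=O(t^{-k})$ for every $k$.

The distance to each point of $\cM$ is nonincreasing, so
$d(\vp_t,\vp_{t'})\le2\delta(t)$ for $t'>t$. Thus $\vp_t$ converges to a point
in the closure of $\cM$. Bounded subsets of $\cM$ have bounded entropy, so by
Lemma \ref{CC}(b) the limit lies in $\cM$. We take the limit metric as the
reference form $\om$, which changes only the constants. By \eqref{norm} and
\eqref{slope}, for $t\ge1$,
\begin{equation}\label{decay}
d(0,\vp_t)\le2\delta(t),\qquad
E(\vp_t)=\nu(\vp_t)+J_{\Ric(\om)}(\vp_t)\le C\delta(t-1).
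\end{equation}

\emph{Step 2. A uniform $C^0$ bound.} Let $g=\om_{\vp_t}^n/\om^n$. We have
$E(\vp_t)=\int(g\log g-g+1)\,d\mu$. This integrand is nonnegative, and it is at
least $g$ where $g\ge e^2$. For $0<b<a$, H\"older's inequality and Theorem
\ref{weak} therefore give
\begin{equation}\label{interp}
\int_{\{g\ge e^2\}}g^{1+b}\,d\mu\le E(\vp_t)^{1-b/a}\,e^{Cb(1+t)} .
\end{equation}
For large $t$ take $b=1/t$. Since $\log^{n+1}g\le Ct^{n+1}g^{1/t}$ for $g\ge1$,
Step 1 gives
\[
\int_Mg\log^{n+1}(e+g)\,d\mu\le C+Ct^{n+1}E(\vp_t)^{1/2}\le C .
\]
By Ko\l odziej's theorem, $\osc\vp_t\le C$ for all $t$.

\emph{Step 3. Conclusion.} We can now apply Lemma \ref{error2} with $\tau=1$.
It gives $\delta(t+s)\le C\delta(t)/s$, so $\delta(t)$ decays exponentially. By
\eqref{decay}, so does $E(\vp_t)$. Taking a fixed small $b$ in \eqref{interp},
we find that $\|g\|_{L^{p'}}$ is bounded uniformly in $t$, with $p'=1+b$.

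Hence $\vp_t$ is bounded in some H\"older space, while
$\|\vp_t\|_{L^2(\mu)}\le C\delta(t)$. Interpolation gives exponential
convergence in $C^{\alpha'}$ for some $\alpha'>0$. The last assertion of the
theorem is Proposition \ref{geometry}, with $p'$ in place of $p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient flows in
metric spaces and in the space of probability measures}, 2nd ed.,
Birkh\"auser, 2008.

\bibitem{Ba} M. Ba\v c\'ak, \emph{Convex analysis and optimization in Hadamard
spaces}, De Gruyter, 2014.

\bibitem{BB} R. J. Berman and B. Berndtsson, Convexity of the $K$-energy on the
space of K\"ahler metrics and uniqueness of extremal metrics, \emph{J. Amer.
Math. Soc.} 30 (2017), 1165--1196.

\bibitem{BDL} R. J. Berman, T. Darvas and C. H. Lu, Convexity of the extended
$K$-energy and the large time behavior of the weak Calabi flow, \emph{Geom.
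Topol.} 21 (2017), 2945--2988.

\bibitem{Ca} E. Calabi, Extremal K\"ahler metrics, in \emph{Seminar on
Differential Geometry}, Ann. of Math. Stud. 102 (1982), 259--290.

\bibitem{CaCh} E. Calabi and X. X. Chen, The space of K\"ahler metrics II,
\emph{J. Differential Geom.} 61 (2002), 173--193.

\bibitem{Car} G. Carron, In\'egalit\'es isop\'erim\'etriques de Faber--Krahn et
cons\'equences, \emph{S\'emin. Congr.} 1 (1996), 205--232.

\bibitem{Ch1} X. X. Chen, The space of K\"ahler metrics, \emph{J. Differential
Geom.} 56 (2000), 189--234.

\bibitem{Ch2} X. X. Chen, On the lower bound of the Mabuchi energy and its
application, \emph{Int. Math. Res. Not.} (2000), 607--623.

\bibitem{Ch3} X. X. Chen, Space of K\"ahler metrics III. On the lower bound of
the Calabi energy and geodesic distance, \emph{Invent. Math.} 175 (2009),
453--503.

\bibitem{CC1} X. X. Chen and J. Cheng, On the constant scalar curvature
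K\"ahler metrics (I). A priori estimates, \emph{J. Amer. Math. Soc.} 34 (2021),
909--936.

\bibitem{CC2} X. X. Chen and J. Cheng, On the constant scalar curvature
K\"ahler metrics (II). Existence results, \emph{J. Amer. Math. Soc.} 34 (2021),
937--1009; arXiv:1801.00656.

\bibitem{CH} X. X. Chen and W. He, The complex Monge--Amp\`ere equation on
compact K\"ahler manifolds, \emph{Math. Ann.} 354 (2012), 1583--1600.

\bibitem{Chr} P. T. Chru\'sciel, Semi-global existence and convergence of
solutions of the Robinson--Trautman (2-dimensional Calabi) equation,
\emph{Comm. Math. Phys.} 137 (1991), 289--313.

\bibitem{Da} T. Darvas, The Mabuchi geometry of finite energy classes,
\emph{Adv. Math.} 285 (2015), 182--219.

\bibitem{DDG} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej
and A. Zeriahi, H\"older continuous solutions to Monge--Amp\`ere equations,
\emph{J. Eur. Math. Soc.} 16 (2014), 619--647.

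\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial
differential equations of second order}, Springer, 2001.

\bibitem{GuT} V. Guedj and T. D. T\^o, K\"ahler families of Green's functions,
arXiv:2405.17232.

\bibitem{GPSS1} B. Guo, D. H. Phong, J. Song and J. Sturm, Diameter estimates
in K\"ahler geometry, arXiv:2209.09428.

\bibitem{GPSS2} B. Guo, D. H. Phong, J. Song and J. Sturm, Sobolev inequalities
on K\"ahler spaces, arXiv:2311.00221.

\bibitem{Hi} T. Hisamoto, Lower bound of the Calabi functional and
non-Archimedean $K$-energy, arXiv:2611.11938.

\bibitem{Hu} H. Huang, Toric surfaces, $K$-stability and Calabi flow,
\emph{Math. Z.} 276 (2014), 953--968.

\bibitem{Ko} S. Ko\l odziej, The complex Monge--Amp\`ere equation, \emph{Acta
Math.} 180 (1998), 69--117.

\bibitem{LWZ} H. Li, B. Wang and K. Zheng, Long-time existence of the Calabi
flow on K\"ahler surfaces with bounded Sobolev constants, arXiv:2610.05217.

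\bibitem{LZZ} H. Li, L. Zhang and K. Zheng, Calabi flow with bounded $L^p$
scalar curvature, arXiv:2312.05816.

\bibitem{LZ} H. Li and K. Zheng, K\"ahler non-collapsing, eigenvalues and the
Calabi flow, \emph{J. Funct. Anal.} 267 (2014), 1593--1636.

\bibitem{Lu} Y.-C. Lu, Holomorphic mappings of complex manifolds, \emph{J.
Differential Geom.} 2 (1968), 299--312.

\bibitem{MMS} D. Matthes, R. J. McCann and G. Savar\'e, A family of nonlinear
fourth order equations of gradient flow type, \emph{Comm. Partial Differential
Equations} 34 (2009), 1352--1397.

\bibitem{OA} OpenAI, A finite-time singularity of Calabi flow on projective
space, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Sc} G. Schumacher, Positivity of relative canonical bundles and
applications, \emph{Invent. Math.} 190 (2012), 1--56.

\bibitem{St1} J. Streets, Long time existence of minimizing movement solutions
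of Calabi flow, \emph{Adv. Math.} 259 (2014), 688--729.

\bibitem{St2} J. Streets, The consistency and convergence of $K$-energy
minimizing movements, \emph{Trans. Amer. Math. Soc.} 368 (2016), 5075--5091.

\bibitem{Ti} G. Tian, On K\"ahler--Einstein metrics on certain K\"ahler
manifolds with $C_1(M)>0$, \emph{Invent. Math.} 89 (1987), 225--246.

\bibitem{Ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold
and the complex Monge--Amp\`ere equation I, \emph{Comm. Pure Appl. Math.} 31
(1978), 339--411.

\bibitem{ZZ} W. Zhang and Y. Zhang, Green's function estimates for compact
K\"ahler manifolds and applications, arXiv:2508.13646.

\end{thebibliography}

\end{document}
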